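# Baxter's formula and a uniform spectral gap for proper colourings of the triangular lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1986 Baxter derived an infinite product for the number per site of proper $q$-colourings of the triangular lattice, using a Bethe Ansatz and unproved assumptions on its roots. We prove this formula for every integer $q\ge5$. For a family of planar pieces of the lattice, we prove it for the chromatic polynomial at every real $q>4$. We also show that, for every integer $q\ge 5$, the transfer matrix of a strip has a spectral gap that does not close as the width grows. The proof uses no Bethe roots. It treats the gluing of domains as an algebra and relies on a local eigenvalue equation valid up to a morphism. The new step is to show that the block discarded by this morphism is exponentially small.

## 1. Introduction

### 1.1 Context and results

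The triangular lattice is $\mathbb Z^2$ with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. Let $Z_n(q)$ be the number of proper $q$-colourings of its rhombus with $n\times n$ vertices. Building on work of Nienhuis [12], Baxter [1, 2] predicted that $Z_n(q)^{1/n^2}$ tends, for $q>4$, to
$$
W(q)=-\frac1y\prod_{j\ge1}\frac{(1-y^{6j-3})(1-y^{6j-2})^2(1-y^{6j-1})}{(1-y^{6j-5})(1-y^{6j-4})(1-y^{6j})(1-y^{6j+1})},\tag{1}
$$
where $q=2-y-1/y$ and $-1<y<0$. For example, $W(5)\approx2.2641$. The model is expected to be critical at $q=4$ and to have a finite correlation length for $q\ge5$; see [13, 17].

We know of no proof of (1). We prove that, for every integer $q\ge5$ and every $n\ge1$,
$$
W(q)^{n^2}\le Z_n(q)\le q(q-1)^{2n-2}\,W(q)^{(n-1)^2}.
$$
We also prove that correlations along a strip decay exponentially, at a rate independent of its width. We do not prove uniqueness of the infinite-volume Gibbs measure.

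### 1.2 The proof in a nutshell

Simon [15] regards the partition functions of planar domains as elements of an algebra whose products are gluings in the two directions. He proposes to replace the asymptotic analysis of Bethe roots by local, size-independent eigenvalue equations. These hold only up to a morphism, which typically extracts one block from a triangular product of matrices. Our proof resembles this scheme and rests on three observations.

- **Gluing gives an algebra.** Its structure constants are polynomials in $q$, so $q$ can vary continuously.
- **A face can be read as an operator in either direction.** With a spectral parameter $w$, the two readings are unitary on the two boundary circles of an annulus. The colouring problem sits inside the annulus, where the maximum principle applies.
- **Two stacked faces reduce to one, up to a morphism.** The discarded block is unitary on one circle and vanishes at an interior point. Its contribution to a long row is therefore exponentially small.

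In the limit of large width, every normalised eigenvalue then solves one functional equation. Its solutions split into a single maximal one and others that are smaller by a fixed factor. Moving $q$ to infinity shows that the maximal solution occurs exactly once.

### 1.3 A map of the paper

Section 2 constructs the gluing algebra. Section 3 contains all the local identities. Section 4 assembles them along a strip, and Section 5 analyses the large width limit. Section 6 returns to colourings.

### 1.4 Relations with earlier approaches

**Spatial mixing.** Exponential decay of correlations was proved for $q\ge11$ by Salas and Sokal [13], for $q\ge10$ by Goldberg, Martin and Paterson [7], and for $q\ge9$ by Jalsenius [10]. The last is the lowest published threshold known to us. In their ranges these works control arbitrary boundary conditions, which we do not. For $5\le q\le7$, single-site dynamics can be stuck: no site of the colouring $(i,j)\mapsto i+2j \bmod q$ can be recoloured. Planarity alone is also unlikely to help, since approximate counting of planar $q$-colourings is NP-hard for $q\ge4$ [8]. For the entropy, non-matching upper and lower bounds are known [14].

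**Integrability.** Our face weights are the Izergin–Korepin solution of the Yang–Baxter equation [9], whose relation to this problem is developed in [20]. The gluing algebra is the chromatic algebra of Fendley and Krushkal [6]. The commuting double-row construction is due to Sklyanin [16], and its fusion to Mezincescu and Nepomechie [11]; see [4] for face models. Guessing a free energy from unitarity and crossing is the inversion method of Stroganov and Baxter [18, 3]. We reprove the algebraic identities that we need.

**Rigorous exact solutions.** Several of Baxter's formulas for the six-vertex and ferromagnetic random-cluster models are now theorems [5, 21]. Those results concern different models.

### 1.5 Notations and theorems

Throughout,
$$
x=-1/y>1,\qquad q=2+x+1/x,\qquad w^*=-x^3/w,\qquad \mathbb A=\{1\le|w|\le x^3\}.
$$
The Green function of $\mathbb A$ is $\mathfrak g$. Adjoints are written $\dagger$, and $\delta(a,b)$ is the Kronecker symbol.

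- Theorem 1: an approximate equation for all eigenvalues.
- Theorem 2: a dichotomy in the spectrum.
- Theorem 3: the top eigenvalue and the gap of a strip.
- Theorem 4: Baxter's formula.

## 2. Colourings as an algebra of gluings

### 2.1 Integer values of $q$

Let $\mathcal H_n$ be the space of functions of a proper colouring $\sigma=(\sigma_0,\dots,\sigma_n)$ of a path. A pair $(\sigma,\sigma')$ with $\sigma_0=\sigma'_0$ and $\sigma_n=\sigma'_n$ is a proper colouring of a cycle of length $2n$.

Call a partition $\pi$ of this cycle *admissible* if it is non-crossing and no block contains two neighbours. Let $\delta_\pi$ be the indicator that the colouring is constant on each block. We view it as a matrix on $\mathcal H_n$, vanishing unless the end colours agree. Let $\mathcal C_n$ be the span of the admissible $\delta_\pi$.

We use the matrix product, the adjoint, the inclusion $\mathcal C_n\subset\mathcal C_{n+1}$, and the partial trace
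$$
(\operatorname{Tr}_{n+1}K)(\sigma,\sigma')=\delta(\sigma_n,\sigma'_n)\sum_{u\ne\sigma_n}K(\sigma u,\sigma'u).
$$
We also use the traces $\operatorname{tr}_=$ and $\operatorname{tr}_{\ne}$, taken over paths with prescribed end colours $a=b$ and $a\neq b$ respectively. Then $\operatorname{tr}=\operatorname{tr}_=+(q-1)\operatorname{tr}_{\ne}$ is $1/q$ times the full trace.

All these operations have coefficients in $\mathbb Z[q]$ on the $\delta_\pi$. To see this, write $1-\delta$ on each edge that becomes interior, expand, and sum over the interior colours. Each term is a power of $q$ times some $\delta_\pi$. The partition $\pi$ is non-crossing by planarity, and the term vanishes unless $\pi$ is admissible.

### 2.2 Real values of $q$

For $q\ge2n$ the admissible $\delta_\pi$ are linearly independent, as one sees by evaluating them on colourings with prescribed colour classes. The structure constants therefore define a $*$-algebra $\mathcal C_n(q)$ for every real $q$, with the same operations.

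We shall use the following transfer principle without comment. An identity with coefficients rational in $x$, valid for the matrices at all large integers $q$, is valid in $\mathcal C_n(q)$.

**Lemma 2.1 (positivity).** *For $q>4$, the form $\operatorname{tr}(K^\dagger K')$ is positive definite. Hence $\mathcal C_n(q)$ is a $C^*$-algebra, and $\operatorname{Tr}_{n+1}$ is a positive map of norm $q-1$. For integer $q\ge 5$, the matrices above form a $*$-representation of it.*

*Proof.* Consider the matrix $(q^{|\pi\vee\pi'|})$ indexed by all non-crossing partitions of the cycle, the join being taken among all set partitions. By Tutte's formula [19], the zeros of its determinant lie in $[0,4)$. At large integers it is a Gram matrix of independent functions. It is therefore positive definite for all $q>4$.

Multiply an admissible $\delta_\pi$ by $\prod(1-\delta)$ over the edges of the cycle. The result is $\delta_\pi$ plus non-admissible non-crossing terms, so these vectors are independent. The form $q\operatorname{tr}(K^\dagger K')$ is Tutte's form restricted to their span.

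Finally, $\operatorname{Tr}_{n+1}/(q-1)$ is the trace-preserving conditional expectation onto $\mathcal C_n(q)$. ∎

## 3. Face weights and their local identities

### 3.1 Definition and unitarity

Put
$$
G(w)=\frac{w-x^2}{x(1-w)},\qquad \alpha(w)=-\frac{(1-w)(1-w^*)}{x^2},\qquad \rho(w)=\alpha(w)G(w)=\frac{(x^2-w)(w+x^3)}{x^3w}.
$$
Since $w=(G+x)/(G+1/x)$, we have
$$
\begin{gathered}
G(vw)\big(G(v)+G(w)+q-2\big)=G(v)G(w)-1,\\
G(w)+G(1/w)=2-q,\qquad G(w)G(x^2/w)=1.
\end{gathered}\tag{2}
$$
A square face whose corners are properly coloured $a,b,c,d$, in cyclic order, receives the weight
$$
\mathsf F_w(a,b,c,d)=\alpha(w)+\rho(w)\,\delta(b,d)+\rho(w^*)\,\delta(a,c).
$$
A quarter turn replaces $w$ by $w^*$. At $w=x^2$ the weight is $\alpha(x^2)(1-\delta(a,c))$, with $\alpha(x^2)>0$. This adds the diagonal edge and gives the triangular lattice.

Let $X_j(w)$ be the operator that changes $\sigma_j$ only, with entries $\mathsf F_w(\sigma_{j-1},\sigma_j,\sigma_{j+1},\sigma'_j)$. Let $P_j$ be the orthogonal projection onto functions that do not depend on $\sigma_j$ and are supported on $\sigma_{j-1}\ne\sigma_{j+1}$. Define $E_j$ likewise, with support $\sigma_{j-1}=\sigma_{j+1}$. Direct computation gives
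$$
X_j(w)=\rho(w)\big[1-P_j-E_j+p_1(w)P_j+p_0(w)E_j\big],\tag{3}
$$
where
$$
p_1(w)=\frac{1-x^2w}{w-x^2},\qquad p_0(w)=\frac{1+x^3w}{w+x^3}.
$$
Consequently
$$
X_j(w)X_j(1/w)=\rho(w)\rho(1/w),\qquad X_j(w)^\dagger=X_j(\bar w),\tag{4}
$$
and $X_j(w)/\rho(w)$ is unitary for $|w|=1$.

Three special values will be needed. The operator $X_j(1)$ is a scalar. The operator $X_j(x^2)$ is a multiple of $P_j$. The operator $\Gamma_j=X_j(x^{-2})$ is positive semidefinite, and its kernel is the range of $P_j$.

### 3.2 The star–triangle relation

**Lemma 3.1.** *Let $w_2w_4w_6=-x^3$, $b_j=G(w_j)$ and $h_j=G(w_j^*)$. For a proper colouring $\sigma_1,\dots,\sigma_6$ of a hexagon, put $d_j=\delta(\sigma_{j-1},\sigma_{j+1})$ and*
$$
\Phi=\sum_{u\notin\{\sigma_1,\sigma_3,\sigma_5\}}\ \prod_{j=2,4,6}\big(1+b_j\delta(u,\sigma_j)+h_jd_j\big).
$$
*Then $\Phi$ is invariant under the half-turn $\sigma_j\mapsto\sigma_{j+3}$. Equivalently,*
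$$
X_j(v)X_{j+1}(vw)X_j(w)=X_{j+1}(w)X_j(vw)X_{j+1}(v).\tag{5}
$$

*Proof.* Put $\ell_j=\delta(\sigma_j,\sigma_{j+3})$. Let $\tau$ and $\tau'$ be the indicators that the three odd, respectively even, vertices have one colour. Sums run over $j\in\{2,4,6\}$, with $\{j,k,l\}=\{2,4,6\}$.

We have $d_jd_k=\tau$ and $\ell_jd_k=0$, and the number of allowed colours $u$ is $q-3+\sum d_j-\tau$. Expanding gives
$$
\begin{aligned}
\Phi={}&q-3+\sum b_j(1-\ell_j)+\sum h_jb_kb_l\,d_jd_{j+3}\\
&+\sum\Big[\big(1+h_j(q-2+b_k+b_l)\big)d_j+b_kb_l\,d_{j+3}\Big]+H\tau+b_2b_4b_6\,\tau',
\end{aligned}\tag{6}
$$
where
$$
H=-1+\sum h_j+(q-1)\Big(\sum h_kh_l+h_2h_4h_6\Big)+\sum b_jh_kh_l.
$$
The first line of (6) is invariant under the half-turn. Since $h_j=G(w_kw_l)$, the first identity in (2) shows that $d_j$ and $d_{j+3}$ have the same coefficient. It remains to prove $H=b_2b_4b_6$.

Fix a generic $w_6$ and regard $H-b_2b_4b_6$ as a rational function of $w_2$. It is finite at $0$ and $\infty$. Its only possible poles are simple and come from $b_2,h_2,b_4,h_4$.

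At the pole of $b_2$ we have $w_4w_6=-x^3$. The coefficient of $b_2$ is $h_4h_6-b_4b_6$, which vanishes because $h_4=b_6$ and $h_6=b_4$.

At the pole of $h_2$ we have $w_4w_6=1$. The coefficient of $h_2$ is
$$
1+(q-1)(h_4+h_6+h_4h_6)+b_4h_6+b_6h_4.
$$
On the range of $E_j$, (4) reads $\big(b_4+(q-1)(1+h_4)\big)\big(b_6+(q-1)(1+h_6)\big)=b_4b_6$. Together with $b_4+b_6=2-q$, this makes the coefficient vanish.

The other two poles are symmetric, so the function does not depend on $w_2$. By symmetry it is constant on the whole surface $w_2w_4w_6=-x^3$. At $w_2=w_4=w_6=-x$ we have $b_j=-1$ and $h_j=0$, and its value is $0$.

Equation (5) is the case of the parameters $v,(vw)^*,w$. ∎

### 3.3 Two faces reduce to one

Let $\Delta_j:\mathcal H_n\to\mathcal H_{n+1}$ insert a site. Thus $(\Delta_jf)(\sigma)$ is the value of $f$ on $\sigma$ with $\sigma_j$ deleted if $\sigma_{j-1}\ne\sigma_{j+1}$, and is $0$ otherwise. Then $\Delta_j\Delta_j^\dagger=(q-2)P_j$.

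**Lemma 3.2 (reduction up to a morphism).** *With $\chi(w)=(xw-1)(w+x^4)/(x^3w)$,*
$$
\begin{aligned}
X_j(w/x)X_{j+1}(xw)\,\Delta_j&=\chi(w)\,\Delta_{j+1}X_j(-w),\\
X_{j+1}(w/x)X_j(xw)\,\Delta_{j+1}&=\chi(w)\,\Delta_jX_j(-w).
\end{aligned}\tag{7}
$$

*Proof.* Take $w_2=w/x$, $w_4=(xw)^*$ and $w_6=x^2$, so that $b_6=0$ and $h_6=-1$. Suppose $\sigma_1\ne\sigma_5$. Then $\alpha(w/x)\alpha(xw)\Phi$ is the entry of the first left-hand side between the paths $(\sigma_1,\sigma_2,\sigma_3,\sigma_4)$ and $(\sigma_1,\sigma_5,\sigma_4)$.

In (6), the coefficients of $d_2$ and $d_4$ vanish, and (2) gives $q-3+b_2+b_4=-b_2b_4$. Since $d_3\ell_2=d_3\ell_4=0$,
$$
\Phi=-b_2b_4\,(1-d_3)\,(1+\ell_2/b_4+\ell_4/b_2).
$$
By (2), $1/b_4=G(-w)$ and $1/b_2=G((-w)^*)$. This gives the first identity, with the factor $-\rho(w/x)\rho((xw)^*)/\alpha(-w)=\chi(w)$. The second identity is its mirror image. ∎

### 3.4 The candidate eigenvalue per face

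Define
$$
k(w)=\prod_{j\ge1}\frac{(1-y^{6j-1}w)(1-y^{6j}w)}{(1-y^{6j+2}w)(1-y^{6j+3}w)},\qquad \kappa(w)=x^2k(w)k(w^*).
$$
The function $\kappa$ is holomorphic and zero-free for $x^{-2}<|w|<x^5$. Telescoping gives
$$
k(w)k(w/y^3)=(1-y^2w)(1-y^3w),\qquad k(w/y)k(yw)=(1-y^4w)k(w).
$$
Hence
$$
\kappa(w^*)=\kappa(w),\qquad \kappa(w)\kappa(1/w)=\rho(w)\rho(1/w),\qquad \kappa(xw)\kappa(w/x)=\chi(w)\kappa(-w).\tag{8}
$$
In particular, $|\kappa|=|\rho|$ on the unit circle. Comparison with (1) gives $\kappa(x^2)=\alpha(x^2)W(q)$.

## 4. From local identities to strips

### 4.1 A commuting family

For $N\ge2$ put
$$
J(w)=X_N(w)\cdots X_1(w)\,X_1(w)\cdots X_N(w),\qquad t(w)=\operatorname{Tr}_{N+1}J(w)\in\mathcal C_N(q).
$$
For integer $q$ and paths $\sigma,\sigma'$ with the same end colours,
$$
t(w)(\sigma,\sigma')=\sum_{\mu_0,\dots,\mu_N}\prod_{j=1}^N\mathsf F_w(\sigma_{j-1},\sigma_j,\mu_j,\mu_{j-1})\,\mathsf F_w(\sigma'_{j-1},\sigma'_j,\mu_j,\mu_{j-1}),\tag{9}
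$$
where all faces are properly coloured. At $w=x^2$ the sum over $\mu_0$ gives $q-2$, so
$$
t(x^2)=(q-2)\,\alpha(x^2)^{2N}\,\mathsf T.\tag{10}
$$
Here $\mathsf T(\sigma,\sigma')$ counts the proper colourings of a path $\mu_1,\dots,\mu_N$ with $\mu_j\notin\{\sigma_{j-1},\sigma_j,\sigma'_{j-1},\sigma'_j\}$.

Thus $\mathsf T$ is the two-row transfer matrix of a strip of the triangular lattice. Long rows of $N+1$ sites alternate with short rows of $N$ sites. The end sites of the long rows form two walls with constant colours. For real $q$, (10) defines $\mathsf T$. It is positive semidefinite, because $J(x^2)$ is.

Products of two such matrices are described by
$$
K(v,w)=J(v)\,X_{N+1}(vw)\,J(w)\in\mathcal C_{N+2}(q).
$$
Put $A_j(v,w)=X_j(v)X_{j+1}(w)$ and $B_j(v,w)=X_{j+1}(v)X_j(w)$. Induction on $N$, using (5), gives
$$
K=A_N\cdots A_1\,X_1(vw)\,B_1\cdots B_N.\tag{11}
$$
Equation (5) also gives
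$$
X_{j+1}(v/w)A_j(v,w)=A_j(w,v)X_j(v/w),\qquad X_j(v/w)B_j(v,w)=B_j(w,v)X_{j+1}(v/w).\tag{12}
$$
Write $\mathbf{Tr}=\operatorname{Tr}_{N+1}\operatorname{Tr}_{N+2}$. From its definition, $\mathbf{Tr}(YK)=\mathbf{Tr}(KY)$ whenever $Y$ is a combination of $1$, $P_{N+1}$ and $E_{N+1}$. We refer to this as cyclicity.

**Lemma 4.1.** *Put*
$$
\eta(z)=\rho(z^*)\rho(1/z^*)=\frac{(z+x)(1-z)(z+x^5)(z-x^6)}{x^7z^2}.
$$
*Then*
$$
\eta(vw)\,t(v)t(w)=\mathbf{Tr}\big[X_{N+1}(x^6/(vw))\,K(v,w)\big].\tag{13}
$$

*Proof.* For $Y\in\mathcal C_n$ we claim that
$$
\operatorname{Tr}_{n+1}\big[X_n(x^6/z)\,Y\,X_n(z)\big]=\eta(z)\operatorname{Tr}_nY.
$$
On the left, the summed colour $\sigma_{n+1}$ belongs to two faces only. After a quarter turn, these faces have parameters $1/z^*$ and $z^*$. By (4), the sum equals $\eta(z)\,\delta(\sigma_{n-1},\sigma'_{n-1})$. The remaining sum, over the last colour of $Y$, is $\operatorname{Tr}_nY$.

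Apply the claim with $n=N+1$ and $Y=J(v)$. Then multiply by $J(w)$ and apply $\operatorname{Tr}_{N+1}$. ∎

**Proposition 4.2.** *The elements $t(w)$ commute. They satisfy $t(w)^\dagger=t(\bar w)$ and $t(w^*)=t(w)$, and $\|t(w)\|\le(q-1)|\kappa(w)|^{2N}$ on $\mathbb A$.*

*Proof.* By (11) and (12), $X_{N+1}(v/w)K(v,w)=K(w,v)X_{N+1}(v/w)$. The factor $X_{N+1}(v/w)$ is generically invertible, so (13) and cyclicity give commutation. The formula for the adjoint follows from (4).

For the symmetry, fix $\sigma,\sigma'$ in (9). Let $L_j(w)$ be the $j$-th factor, viewed as a matrix in $(\mu_{j-1},\mu_j)$. Put $z=-x^3/w^2$ and $Y_j(\mu,\mu')=\mathsf F_z(\sigma_j,\mu,\sigma'_j,\mu')$. Lemma 3.1, with the parameters $z,w,w$, gives $Y_{j-1}L_j(w)=L_j(w^*)Y_j$.

Since $\sigma_0=\sigma'_0$ and $\sigma_N=\sigma'_N$, the constant vector is an eigenvector of both $Y_0$ and $Y_N$, with eigenvalue $\rho(z)p_0(z)$. Hence $t(w)=t(w^*)$.

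On the unit circle $J/\rho^{2N}$ is unitary, so Lemma 2.1 gives the norm bound there. Symmetry gives it on $|w|=x^3$, and the maximum principle gives it on $\mathbb A$. ∎

The Laurent coefficients of $t$ are therefore commuting self-adjoint elements. Each joint eigenvalue is a real Laurent polynomial $\Lambda(w)$. We call $R=\Lambda/\kappa^{2N}$ a *normalised eigenvalue*. It satisfies
$$
|R|\le q-1\ \text{ on }\mathbb A,\qquad R(w^*)=R(w),\qquad R(\bar w)=\overline{R(w)}.
$$

### 4.2 The discarded block is small

Put
$$
f(z)=\frac{(1+z/x^3)(1-z/x^8)}{(1+z/x^5)(1-z/x^6)},\qquad \varphi(z)=f(z)f(x^6/z).
$$

**Theorem 1 (approximate eigenvalue equation).** *There is a continuous function $C(x)$, polynomially bounded as $x\to\infty$, such that every normalised eigenvalue satisfies*
$$
\big|R(xw)R(w/x)-\varphi(w^2)R(-w)\big|\le C(x)\,e^{-2N\mathfrak g(w,x)}\qquad(x\le|w|\le x^2).\tag{14}
$$

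*Proof.* Use the parameters $(w/x,xw)$ in $K$, $A_j$ and $B_j$. Put $z=w^2$ and $P_j^\perp=1-P_j$.

*The retained block.* By (7) and (11),
$$
K\Delta_{N+1}=\chi(w)^{2N}\rho(z)p_1(z)\,\Delta_{N+1}J(-w).
$$
Moreover $\mathbf{Tr}[\Delta_{N+1}J\Delta_{N+1}^\dagger]=(q-2)\operatorname{Tr}_{N+1}J$, and substitution gives
$$
\rho(z)p_1(z)\,\rho(x^6/z)p_1(x^6/z)=\eta(z)\varphi(z).
$$
Insert $P_{N+1}+P_{N+1}^\perp$ in (13) and use cyclicity. We obtain
$$
D(w):=\mathbf{Tr}\big[X_{N+1}(x^6/z)P_{N+1}^\perp K\big]=\eta(z)\big[t(xw)t(w/x)-\varphi(z)\chi(w)^{2N}t(-w)\big].
$$
The left side shows that $D$ is a Laurent polynomial. The right side shows that $D(w^*)=D(w)$.

*An interior zero.* By (7), $A_j$ maps the range of $P_j$ into that of $P_{j+1}$, and $B_j$ does the reverse. With $\bar A_j=P_{j+1}^\perp A_j$ and $\bar B_j=P_j^\perp B_j$, it follows that
$$
P_{N+1}^\perp K=\bar A_N\cdots\bar A_1\,X_1(z)\,\bar B_1\cdots\bar B_N.
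$$
At $w=x$, $A_j$ is a multiple of $P_{j+1}$ and $B_j$ is a multiple of $P_j$. All the $\bar A_j$ and $\bar B_j$ vanish there, so $D$ has a zero of order at least $2N$ at $w=x$.

*The boundary bound.* For $|w|=1$, equations (4), (8) and (12) give
$$
A_j^\dagger\,\Gamma_{j+1}A_j=|\kappa(xw)\kappa(w/x)|^2\,\Gamma_j,\qquad B_j^\dagger\,\Gamma_jB_j=|\kappa(xw)\kappa(w/x)|^2\,\Gamma_{j+1}.
$$
Invert $\Gamma_j$ on the range of $P_j^\perp$. The operators $\Gamma_{j+1}^{1/2}\bar A_j\Gamma_j^{-1/2}$ and $\Gamma_j^{1/2}\bar B_j\Gamma_{j+1}^{-1/2}$ then have norm at most $|\kappa(xw)\kappa(w/x)|$. The intermediate factors $\Gamma^{\pm1/2}$ cancel in the product, so
$$
\|D(w)\|\le C_1(x)\,|\kappa(xw)\kappa(w/x)|^{2N}.
$$
The constant $C_1$ comes from $(q-1)^2$, the norms of $X(z)$ and $X(x^6/z)$, and the ratio of the two non-zero eigenvalues of $\Gamma$. It can be taken continuous and polynomially bounded. By symmetry, the same bound holds on $|w|=x^3$.

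*Conclusion.* The function $\kappa(xw)\kappa(w/x)$ has no zero on $\mathbb A$. The maximum principle, together with the zero at $x$, gives
$$
\|D(w)\|\le C_1(x)\,|\kappa(xw)\kappa(w/x)|^{2N}e^{-2N\mathfrak g(w,x)}.
$$
Pass to a joint eigenvalue and use the last identity in (8). Then divide by $\eta(z)$. For $x^2\le|z|\le x^4$ this factor does not vanish, and its modulus is at least $1$ when $x$ is large. ∎

## 5. The spectrum at large width

### 5.1 The limiting equation

We study holomorphic functions on the interior of $\mathbb A$ such that
$$
R(xw)R(w/x)=\varphi(w^2)R(-w)\quad(x<|w|<x^2),\qquad R(w^*)=R(w),\qquad R(\bar w)=\overline{R(w)}.\tag{15}
$$
Let $(\varepsilon_n)_{n\ge1}$ be the periodic sequence $1,1,0,-1,-1,0,\dots$, and put
$$
s(z)=\prod_{n\ge1}f(x^{-2n}z)^{\varepsilon_n},\qquad R_0(w)=s(w^2)\,s(x^6/w^2).
$$
Since $s(x^2z)s(z/x^2)=f(z)s(z)$, the function $R_0$ solves (15). It is holomorphic on $\mathbb A$. Its only zeros there are simple and lie at $\pm ix^{1/2}$ and $\pm ix^{5/2}$. Also $R_0(x^2)>0$, and $R_0(x^2)\to1$ as $x\to\infty$.

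**Lemma 5.1 (rigidity).** *Fix $x_0>1$. There is $\theta<1$ such that, for $x\ge x_0$, every solution of (15) satisfies either $R=R_0$ or $|R(x^2)|\le\theta R_0(x^2)$.*

*Proof.* Suppose $R\not\equiv0$. Since $\varphi(-x^3)=0$, the equation at $w=\pm ix^{3/2}$ gives $R(\pm ix^{5/2})R(\pm ix^{1/2})=0$. The two factors are equal by the symmetry $w\mapsto w^*$, so both vanish. Hence $Q=R/R_0$ is holomorphic and
$$
Q(xw)Q(w/x)=Q(-w).
$$
The formula $Q(w)=Q(-xw)/Q(x^2w)$ continues $Q$ meromorphically across the unit circle. The symmetry continues it across the other circle.

Near the unit circle we have
$$
Q(w)Q(x^2w)=Q(-xw),\qquad Q(-x^3w)Q(-xw)=Q(x^2w).
$$
Hence $Q(w)Q(-x^3w)=1$. On the circle, $Q(-x^3w)=Q(1/w)=\overline{Q(w)}$. It follows that $|Q|=1$ on $\partial\mathbb A$.

If $Q$ has no zero, it is constant, and the equation gives $Q=1$.

Otherwise $Q$ has a zero $w_1$ with $x\le|w_1|\le x^2$. Indeed, a zero $w_0$ with $1<|w_0|<x$ forces a zero at $-xw_0$, and zeros with $|w_0|>x^2$ are handled by symmetry. Therefore $|Q(x^2)|\le e^{-\mathfrak g(x^2,w_1)}$.

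To bound $\mathfrak g$ below, lift to the strip $0<\operatorname{Re}\zeta<3$ by $w=x^\zeta$. The two points have lifts with real parts in $[1,2]$ and imaginary parts at most $\pi/\log x_0$ apart. The Green function of the strip is at most $\mathfrak g$, and it is bounded below on such pairs. ∎

For a normalised eigenvalue put $r=R(x^2)/R_0(x^2)$. By (10), the corresponding eigenvalue of $\mathsf T$ is
$$
\lambda=r\,\frac{R_0(x^2)}{q-2}\,W(q)^{2N}.\tag{16}
$$

**Theorem 2 (spectral dichotomy).** *Fix $x_0>1$ and $\epsilon>0$, and take $\theta$ from Lemma 5.1. There is $N_0$ such that, for all $N\ge N_0$ and all $x\ge x_0$, every normalised eigenvalue satisfies $|r-1|\le\epsilon$ or $|r|\le\theta+\epsilon$.*

*Proof.* Otherwise there is a sequence of counterexamples with $N\to\infty$, along which $x$ converges in $[x_0,\infty]$.

If the limit is finite, the bound $|R|\le q-1$ gives a locally uniformly convergent subsequence. By Theorem 1 its limit solves (15). This contradicts Lemma 5.1.

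Suppose that $x\to\infty$. Comparison of boundary values gives
$$
\mathfrak g(w,x)=\log x+\tfrac23\log|w|-\log|w-x|+O(1).
$$
On $|w|=x^{3/2}$ this is $\frac12\log x+O(1)$, so the error in (14) is eventually below $1/x$ there. Expand
$$
R(w)=a_0+\sum_{n\ge1}a_n\big(w^n+(w^*)^n\big).
$$
Cauchy's estimate on $|w|=x^3$ gives $a_n=O(x^{1-3n})$, uniformly in $n$. Write $\approx$ for equality up to $O(x^{-1/2})$. Then $R(w)\approx a_0+a_1w+a_2w^2$ on $|w|=x^{5/2}$.

Equation (14) at $w=\pm ix^{3/2}$ gives $R(\pm ix^{5/2})\approx0$. Hence $a_1x^{5/2}\approx0$ and $a_0\approx a_2x^5=O(1)$. It follows that
$$
R(x^{5/2})\approx R(x^{1/2})\approx2a_0,\qquad R(-x^{3/2})\approx R(x^2)\approx a_0.
$$
Since $\varphi(x^3)\approx4$, equation (14) at $w=x^{3/2}$ gives $a_0^2\approx a_0$. So the only limit points of $r$ are $0$ and $1$, a contradiction. ∎

### 5.2 Counting the maximal eigenvalues

Fix $q_0>4$ and the corresponding $x_0$. Choose $\epsilon$ and $r_0$ with $\theta+\epsilon<r_0<1-\epsilon$, and fix $N\ge N_0$. Let $\Pi(q)\in\mathcal C_N(q)$ be the spectral projection of $\mathsf T$ onto the eigenvalues with $r>r_0$.

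**Proposition 5.2.** *For every $q\ge q_0$, we have $\operatorname{tr}_=\Pi(q)=\operatorname{tr}_{\ne}\Pi(q)=1$.*

*Proof.* In the regular representation, $\mathsf T$ is a matrix depending polynomially on $q$. By Theorem 2, no eigenvalue crosses the level $r_0$. So $\Pi(q)$ is the projection onto a fixed number of largest eigenvalues, which stay separated from the others. It is therefore a real-analytic and semialgebraic function of $q$, and so are its two traces.

Now let $q\to\infty$ through integers, with $N$ fixed. For given wall colours, $\mathsf T$ has $q^{N-1}(1+O(1/q))$ rows, and every entry is $q^N(1+O(1/q))$. Thus $\mathsf T/q^{2N-1}$ is within $O(1/q)$ in norm of a rank-one projection.

Since $W(q)/q\to1$ and $R_0(x^2)\to1$, formula (16) shows that one eigenvalue has $r\to1$ and all the others have $r\to0$. Both traces therefore equal $1$ at all large integers.

A semialgebraic function with this property equals $1$ on a half-line. Analyticity extends the equality to $[q_0,\infty)$. ∎

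## 6. Applications to colourings

### 6.1 The spectral gap

**Theorem 3 (spectrum of a strip).** *Let $q\ge5$ be an integer. There is $\theta_1=\theta_1(q)<1$ such that, for all large $N$ and all wall colours, the largest eigenvalue $\lambda_0$ of $\mathsf T$ is simple and all the other eigenvalues lie in $[0,\theta_1\lambda_0]$. Whether or not the wall colours are equal,*
$$
\lambda_0=(1+o(1))\,\frac{R_0(x^2)}{q-2}\,W(q)^{2N}\qquad(N\to\infty).
$$

*Proof.* For given wall colours, the matrix $\mathsf T$ is the image of an element of $\mathcal C_N(q)$ under a $*$-representation. So its eigenvalues are non-negative and obey Theorem 2. By Proposition 5.2, exactly one of them has $r>r_0$. Now use (16), with $\epsilon$ arbitrarily small. ∎

Let $\mathcal G_{N,M}$ be the graph formed by $M$ long rows and $M$ short rows arranged cyclically, with each wall contracted to one vertex. It is planar. Its chromatic polynomial is $q\operatorname{tr}\mathsf T^M$, since the two agree at all large integers.

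Fix the wall colours and let $M\to\infty$. By Theorem 3, the uniform colouring of $\mathcal G_{N,M}$ converges locally to a measure $\nu_N$ on the infinite strip.

**Corollary 6.1 (decay of correlations).** *Let $q\ge5$ be an integer and let $N$ be large. Suppose that $F$ depends on the rows at or below a long row, and that $F'$ depends on the rows at or above the $m$-th next long row. Then*
$$
|\operatorname{Cov}_{\nu_N}(F,F')|\le\theta_1^{\,m}\,\|F\|_{L^2(\nu_N)}\|F'\|_{L^2(\nu_N)}.
$$
*Every weak limit of the $\nu_N$ in which both walls go to infinity is a Gibbs measure for uniform proper colourings, and satisfies the same bound.*

*Proof.* Let $\psi\ge0$ be the unit top eigenvector. The long rows form a stationary Markov chain with marginal $\psi^2$. Its transition operator is unitarily equivalent to $\mathsf T/\lambda_0$ on the support of $\psi$, so it has norm at most $\theta_1$ on centred functions. Conditioning on the two long rows gives the bound.

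The bound for local functions and the uniform conditional laws both pass to weak limits. Local functions are dense in $L^2$, which completes the proof. ∎

### 6.2 The entropy

**Theorem 4 (Baxter's formula).**

1. *For every real $q>4$, the chromatic polynomial $P(\mathcal G_{N,M};q)$ is positive for large $N$, and*
$$
P(\mathcal G_{N,M};q)^{1/(2NM)}\longrightarrow W(q)\qquad(N,M\to\infty).
$$
2. *For every integer $q\ge5$ and every $n\ge1$,*
$$
W(q)^{n^2}\le Z_n(q)\le q(q-1)^{2n-2}\,W(q)^{(n-1)^2}.
$$
*In particular, the entropy of proper $q$-colourings of the triangular lattice is $\log W(q)$.*

*Proof.* Let $\lambda_\pm$ be the values of (16) at $r=1\pm\epsilon$. The trace is positive, $\operatorname{tr}1=(q-1)^N$, and $\operatorname{tr}\Pi(q)=q$ by Proposition 5.2. Hence
$$
q\,\lambda_-^M\le\operatorname{tr}\mathsf T^M\le(q-1)^N\lambda_+^M,
$$
which proves the first part.

For the lower bound in the second part, pack $\mathcal G_{N,M}$ with disjoint $n\times n$ rhombi, leaving $O(n(N+M))$ vertices uncovered. Dropping all other constraints gives
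$$
P(\mathcal G_{N,M};q)\le Z_n(q)^{2NM/n^2}\,q^{O(n(N+M))}.
$$
Let $N,M\to\infty$ and use the first part.

For the upper bound, let $\mathcal Z(w)$ be the sum of $\prod\mathsf F_w$ over the proper colourings of the square grid with $n\times n$ vertices. Then $\mathcal Z(x^2)=\alpha(x^2)^{(n-1)^2}Z_n(q)$.

Read along a diagonal, the grid is a product of $(n-1)^2$ operators $X_j(w)$ on $\mathcal H_{2n-2}$, and $\mathcal Z(w)$ is the sum of the entries of this product. On the unit circle, unitarity gives
$$
|\mathcal Z(w)|\le\dim\mathcal H_{2n-2}\,|\kappa(w)|^{(n-1)^2}.
$$
A quarter turn shows that $\mathcal Z(w^*)=\mathcal Z(w)$, so the same bound holds on $|w|=x^3$. By the maximum principle it holds at $w=x^2$. Finally, $\dim\mathcal H_{2n-2}=q(q-1)^{2n-2}$. ∎

## 7. Conclusion and perspectives

### 7.1 A brief summary

Unitarity in the two directions of gluing gives the upper bound on the entropy. The lower bound and the gap come from the local reduction (7), once its discarded block has been shown to be negligible. The gluing algebra supplies the continuous parameter that the colouring model lacks, and so allows the maximal eigenvalues to be counted at $q=\infty$.

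### 7.2 Open questions

**Uniqueness.** Corollary 6.1 concerns monochromatic walls and decay across rows. We have not proved decay along a row, translation invariance of the limits, or uniqueness of the Gibbs measure for $5\le q\le8$.

**The correlation length.** Lemma 5.1 bounds the gap without determining it. Its exact value would require deciding which non-maximal solutions of (15) occur.

**Four colours.** At $q=4$ the annulus collapses to a circle, and the argument does not apply.
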